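\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newenvironment{numitem}{\refstepcounter{equation}\begin{enumerate}%
\item[(\theequation)]}{\end{enumerate}}
\def\Z{{\mathbb Z}}
\def\bd{{\rm bd}}
\def\eps{\varepsilon}

\begin{document}

\title{Integer multiflows in a planar graph\\ with any number of holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the multiflow demand problem in an undirected planar graph in which $k$ faces, called \emph{holes}, are distinguished and the two ends of each demand lie on a common hole. For Eulerian data, a solvable instance is known to have an integer solution when $k\le 3$ and a half-integer one when $k=4$. We show that for $k=5$ there is no bound on the denominators. Nevertheless, for every $k$ we decide whether an integer solution exists, and find one, in $f(k)$ times a strongly polynomial number of operations. The algorithm needs no Eulerian condition when the demands do not cross, which answers a question from Schrijver's book. When $k$ is unbounded, the Eulerian problem is NP-complete, and so is its $1/K$-integer version for each fixed $K$.
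\end{abstract}

\section{Introduction}\label{sec:intr}

The theorems on packing cuts and metrics in planar graphs with holes \cite{Sch89,K94a,K18} are polar counterparts of a series of integrality theorems on multiflows. That series stops at four holes. Here we determine what happens beyond this point.

Let $G=(V,E)$ be an undirected graph embedded in the plane, with \emph{capacities} $c(e)\in\Z_{\ge0}$ of edges and with $k$ distinguished faces $H_1,\dots,H_k$, the \emph{holes}. For each $i$ we are given a set $D_i$ of pairs $st$ of distinct vertices on the boundary $\bd(H_i)$. Each member of the disjoint union $D$ of these sets has a \emph{demand} $g(st)\in\Z_{>0}$. The \emph{multiflow demand problem} is as follows.

\begin{description}
\item[MDP:] Assign nonnegative weights to simple paths of $G$ so that each $st\in D$ is served by $s$--$t$ paths of total weight $g(st)$, and the paths through each edge $e$ have total weight at most $c(e)$.
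\end{description}

\noindent We use the following terminology:

(a) a solution is \emph{$1/K$-integer} if all weights are multiples of $1/K$ (for unit capacities and demands, an integer solution is a set of edge-disjoint paths);

(b) an instance is \emph{Eulerian} if at each vertex the sum of the incident capacities and demands is even;

(c) an instance is \emph{noncrossing} if the pairs of each $D_i$ can be drawn as edges inside $H_i$ without crossings;

(d) the \emph{cut condition} requires that the capacity of each cut be at least the total demand of the pairs that it separates.
\medskip

The known exact results are these.

\begin{numitem}\label{eq:OS}
For $k=1$ \cite{OS} and $k=2$ \cite{Ok}, an Eulerian instance satisfying the cut condition has an integer solution. The same holds for noncrossing Eulerian instances with any $k$ \cite{Sey}.
\end{numitem}
\begin{numitem}\label{eq:34}
A solvable Eulerian instance has an integer solution when $k=3$ \cite{K94b}, and one can be found in strongly polynomial time \cite{BK}. When $k=4$ it need not have an integer solution \cite{K94b}, but it has a half-integer one \cite{K95}.
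\end{numitem}
\begin{numitem}\label{eq:MP}
For noncrossing instances, the existence of an integer solution is NP-complete \cite{MP}. It is decidable in polynomial time if $k$ is fixed and the data are unary \cite{MP}, and also if $|D|$ is fixed and the data are binary \cite{Seb}.
\end{numitem}

\noindent For arbitrary $k$, the cut condition is sufficient up to a constant factor \cite{Kum}.

Two questions arise from \eqref{eq:34}. Does each number of holes have its own bound on the denominators? And can integer solutions be found efficiently for $k\ge4$, where they are no longer guaranteed by fractional ones? We know of no earlier answer to either. A third question, included in the list of open problems in \cite{Sch03}, is whether the first algorithmic result in \eqref{eq:MP} extends to binary data. We answer all three.

\begin{theorem}\label{tm:alg}
There is an algorithm that, given an Eulerian or noncrossing instance of MDP with $k$ holes, finds an integer solution or establishes that there is none. It performs $f(k)\,(|V|+|E|+|D|)^{O(1)}$ arithmetic operations, including rounding, where $f$ is a computable function and the exponent is an absolute constant. For each fixed $k$ it is strongly polynomial.
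\end{theorem}

\begin{theorem}\label{tm:five}
For every integer $m\ge1$ there is a solvable Eulerian instance of MDP with five holes and $20m+15$ edges which has no $1/K$-integer solution unless $m$ divides $K$.
\end{theorem}

\begin{theorem}\label{tm:NP}
For each fixed integer $K\ge1$, it is NP-complete to decide whether an Eulerian instance of MDP with arbitrarily many holes has a $1/K$-integer solution, even if the data are unary and each hole carries at most two pairs.
\end{theorem}

Thus the best denominator that can be guaranteed in the Eulerian case is $1$ for $k\le3$, is $2$ for $k=4$, and does not exist for $k\ge5$. Unless P${}={}$NP, the function $f$ in Theorem~\ref{tm:alg} cannot be a polynomial. Nor can the hypothesis ``Eulerian or noncrossing'' be dropped, since the integer problem is NP-complete for one hole with two crossing pairs \cite{Nav}.

Theorem~\ref{tm:alg} is proved in Sects.~\ref{sec:init}--\ref{sec:alg}. Its core is an exact criterion of integer solvability for any number of holes (Theorem~\ref{tm:crit}). The criterion records only how each hole is situated relative to the paths of each other hole. It consists of inequalities with two unit coefficients, coupled by at most $\binom k3$ further unknowns. Solving it uses linear and integer programming, so our algorithm is not purely combinatorial, unlike those of \cite{BK,K18}. Theorems~\ref{tm:five} and~\ref{tm:NP} are proved in Sects.~\ref{sec:five} and~\ref{sec:NP}, independently of the criterion.

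Several ingredients come from earlier work. Distances in the dual graph were used for planar multiflows in \cite{Has}. Uncrossing followed by integer programming in fixed dimension is the method of \cite{Seb}. Our Helly spaces are discrete hyperconvex spaces \cite{AP}, or, in the Eulerian case, absolute retracts of bipartite graphs \cite{BDS}. Their gluing in Lemma~\ref{lm:tree} is modelled on the projection axioms of \cite{BBF}.

\section{Initial simplifications and the dual network}\label{sec:init}

We first fix notation and conventions.

1) For a function $h$ on a set and a subset $S$, we put $h(S):=\sum(h(e)\colon e\in S)$, and $\chi^S$ is the incidence vector of $S$. An \emph{$st$-join} is a set of edges of $G$ whose vertices of odd degree are exactly $s$ and $t$. It contains an $s$--$t$ path.

2) In Sects.~\ref{sec:init}--\ref{sec:alg} we treat the two cases of Theorem~\ref{tm:alg} together. Put $\theta:=2$ if the instance is Eulerian, and $\theta:=1$ otherwise. We write
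$$
\alpha\succeq\beta\quad\mbox{if $\alpha-\beta$ is a nonnegative integer multiple of $\theta$.}
$$
This relation is transitive, and such relations can be added.

3) We assume that $D\neq\emptyset$ and that $G$ is 2-connected and loopless, so that each face is bounded by a simple cycle. This loses no generality. Indeed, components are treated separately, and the problem for a component splits into independent problems for its blocks. The instance for a block arises by contracting all other edges of the component and discarding loops. It has at most $k$ holes and remains Eulerian or noncrossing. A block with one edge is trivial.
\medskip

\noindent\textbf{Definition.} The \emph{dual network} $N$ has one node for each face that is not a hole. For each hole $H_i$, it has a set $T_i$ of \emph{terminals}, one for each edge of $\bd(H_i)$. The sets $T_i$ are disjoint. Each $e\in E$ is regarded also as an edge of $N$, of length $c(e)$, joining the two nodes that represent the sides of $e$. The node set of $N$ is denoted by $U$, and the distance in $N$ by $d$.
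\medskip

So $N$ is the dual graph with each hole split into nodes of degree one. It may be disconnected. For $X\subseteq U$, let $\delta X\subseteq E$ be the set of edges between $X$ and $U-X$.

A pair $st\in D_i$ divides $\bd(H_i)$ into two paths, and hence $T_i$ into two nonempty parts. For $a,b\in T_i$, let $\mu_i(a,b)$ be the total demand of the pairs in $D_i$ that put $a$ and $b$ in different parts. As $\mu_i$ is a sum of cut-metrics, $\mu_i(a,b)+\mu_i(b,b')-\mu_i(a,b')$ is always nonnegative and even.

Call $X\subseteq U$ an \emph{$st$-set}, for $st\in D_i$, if $X\cap T_i$ is one of the two parts determined by $st$ and $X\cap T_j\in\{\emptyset,T_j\}$ for all $j\ne i$. The complement of an $st$-set is an $st$-set.

\begin{lemma}\label{lm:dual}
{\rm(i)} The $st$-joins are exactly the sets $\delta X$ for $st$-sets $X$.

{\rm(ii)} The length of each cycle of $N$ is divisible by $\theta$.
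\end{lemma}
\begin{proof}
(i) Draw an edge $st$ inside $H_i$. A set $J\subseteq E$ is an $st$-join if and only if $J\cup\{st\}$ has all degrees even, that is, bounds a set of faces of the new plane graph. Such a set of faces contains exactly one of the two halves of $H_i$, and so corresponds to an $st$-set.

(ii) A cycle of $N$ avoids the terminals. So it is a cut of $G$ that contains no edge of a hole, and it separates no pair of $D$. In the Eulerian case its capacity is therefore even.
\end{proof}

\section{Helly spaces}\label{sec:helly}

\noindent\textbf{Definition.} A nonempty metric space $(M,\rho)$ with integer distances is a \emph{Helly space} if $\rho(x,y)+\rho(y,z)\succeq\rho(x,z)$ for all $x,y,z$, and the following holds. Let finitely many points $x^\alpha$ and integers $r_\alpha$ satisfy
\begin{equation}\label{eq:pair}
r_\alpha+r_\beta\succeq\rho(x^\alpha,x^\beta)\quad\mbox{for all $\alpha,\beta$ (including $\alpha=\beta$).}
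\end{equation}
Then some $x\in M$ satisfies $r_\alpha\succeq\rho(x,x^\alpha)$ for all $\alpha$.

\begin{lemma}\label{lm:ext}
Let $\phi$ map the terminals to a Helly space so that $d(a,b)\succeq\rho(\phi(a),\phi(b))$ whenever $d(a,b)<\infty$. Then $\phi$ extends to $U$ so that $\rho(\phi(u),\phi(v))\le c(e)$ for each edge $e=uv$ of $N$.
\end{lemma}
\begin{proof}
Extend $\phi$ one node at a time, maintaining the hypothesis for all mapped nodes. Let $w$ be a new node, and let $u,v$ be mapped nodes in its component. By Lemma~\ref{lm:dual}(ii),
$$d(w,u)+d(w,v)\succeq d(u,v)\succeq\rho(\phi(u),\phi(v)).$$
So the points $\phi(u)$ and the integers $d(w,u)$ satisfy \eqref{eq:pair}, and the definition supplies $\phi(w)$.
\end{proof}

\begin{lemma}\label{lm:wedge}
Let $A,B$ be Helly spaces with exactly one common point $o$. Then $A\cup B$ is a Helly space if we set $\rho(x,y):=\rho(x,o)+\rho(o,y)$ for $x\in A$, $y\in B$.
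\end{lemma}
\begin{proof}
The condition on triples is immediate. Assume \eqref{eq:pair}. The inequality $r_\alpha<\rho(x^\alpha,o)$ cannot hold both for a point of $A$ and for a point of $B$. So we may assume that $r_\beta\ge\rho(x^\beta,o)$ whenever $x^\beta\in B$.

Replace each such $(x^\beta,r_\beta)$ by $(o,\,r_\beta-\rho(x^\beta,o))$. Relation \eqref{eq:pair} clearly persists when at most one of its two members is replaced. When both are, the sum of the new integers is nonnegative and is congruent modulo $\theta$ to $r_\beta+r_{\beta'}-\rho(x^\beta,x^{\beta'})\equiv0$. Hence $A$ contains a point $x$ that suits the new family, and $x$ suits the old family too.
\end{proof}

With each hole we associate the space
$$
M_i:=\{x\in\Z^{T_i}\colon\ x(a)-x(b)\equiv\mu_i(a,b)\pmod\theta\ \mbox{ for all }a,b\in T_i\},
$$
with the distance $\|x-y\|:=\max_a|x(a)-y(a)|$. All coordinates of $x-y$ are congruent modulo $\theta$, so
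\begin{equation}\label{eq:par}
\|x-y\|\equiv x(a)-y(a)\pmod\theta\quad\mbox{for each $a\in T_i$}.
\end{equation}
The vectors $\mu_i(a,\cdot)$ belong to $M_i$, and $\|\mu_i(a,\cdot)-\mu_i(b,\cdot)\|=\mu_i(a,b)$.

\begin{lemma}\label{lm:Mi}
$M_i$ is a Helly space.
\end{lemma}
\begin{proof}
The condition on triples follows from \eqref{eq:par}. Assuming \eqref{eq:pair}, put $x(a):=\min_\beta(x^\beta(a)+r_\beta)$. By \eqref{eq:pair} and \eqref{eq:par}, the numbers under the minimum are congruent modulo $\theta$. So $x\in M_i$ and $\|x-x^\alpha\|\equiv r_\alpha$. Also $x^\alpha(a)-r_\alpha\le x(a)\le x^\alpha(a)+r_\alpha$, where the first inequality comes from \eqref{eq:pair}.
\end{proof}

Next we glue these spaces together. Suppose that a point $p_{ij}\in M_i$ is given for each ordered pair $i\ne j$. For distinct $i,j,l$, say that $i$ is \emph{between} $j$ and $l$ if $p_{ij}\ne p_{il}$. Assume that
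\begin{numitem}\label{eq:between}
among any three distinct indices, at most one is between the other two.
\end{numitem}
Define
$$
M:=\{x\in M_1\times\dots\times M_k\colon\ \mbox{for all $i\ne j$, }\ x_i=p_{ij}\ \mbox{ or }\ x_j=p_{ji}\},
$$
with the distance $\rho(x,y):=\sum_i\|x_i-y_i\|$. For $q\in M_i$, let $\hat q$ be the tuple with $\hat q_i:=q$ and $\hat q_j:=p_{ji}$ for $j\ne i$. By \eqref{eq:between}, $\hat q\in M$.

\begin{lemma}\label{lm:tree}
$M$ is a Helly space.
\end{lemma}
\begin{proof}
We use induction on $k$; the case $k=1$ is Lemma~\ref{lm:Mi}. Choose $j\ne l$ with the largest number of indices between them. We assert that $p_{lh}=p_{lj}$ for all $h\ne l$.

If not, $l$ is between $j$ and some $h$. Let $i$ be any index between $j$ and $l$. By \eqref{eq:between}, $i\ne h$ and $p_{li}=p_{lj}\ne p_{lh}$. So $l$ is between $i$ and $h$, and \eqref{eq:between} gives $p_{ih}=p_{il}\ne p_{ij}$. Thus $i$ is between $j$ and $h$. As $l$ is between $j$ and $h$ too, this contradicts the choice of $j,l$.

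Let $p$ be the common value of the $p_{lh}$. Let $M'$ be the space defined like $M$ from the indices other than $l$, and let $o:=(p_{hl})_{h\ne l}\in M'$. If $x\in M$ and $x_l\neq p$, then $x_h=p_{hl}$ for all $h\ne l$. Hence $M=(M'\times\{p\})\cup(\{o\}\times M_l)$, and Lemma~\ref{lm:wedge} applies.
\end{proof}

These proofs are constructive. Given the points $p_{ij}$, the extension of Lemma~\ref{lm:ext} to the space $M$ is computed in strongly polynomial time.

\section{A criterion of integer solvability}\label{sec:crit}

We first record the case of one hole. The existence statement is known: it is \eqref{eq:OS} for Eulerian instances, and for noncrossing ones see \cite{KP}.

\begin{lemma}\label{lm:one}
An Eulerian or noncrossing instance with $k=1$ that satisfies the cut condition has an integer solution. One can be found in strongly polynomial time.
\end{lemma}
\begin{proof}
Consider the noncrossing case, taking $\theta=1$. Draw $g(st)$ chords in $H_1$ for each pair $st$, without crossings. The resulting regions form a tree whose edges correspond to the chords. A single edge is a Helly space for $\theta=1$, so by Lemma~\ref{lm:wedge} the tree is one as well.

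Map each terminal to the region adjoining it. The images of $a,b$ are at distance $\mu_1(a,b)$. A simple $a$--$b$ path in $N$ is a cut of $G$ that separates demand $\mu_1(a,b)$, so $d(a,b)\ge\mu_1(a,b)$. Extend the map by Lemma~\ref{lm:ext}. For each chord of a pair $st$, the preimage of one side of the corresponding tree edge is an $st$-set $X$. Each $e\in E$ lies in at most $c(e)$ of the joins $\delta X$, which gives an integer solution.

So in both cases a solution exists. For unary data it is found in polynomial time, by the above argument or by the algorithm of \cite{WW}. For binary data, find a fractional solution by Tardos's algorithm \cite{Tar} and decompose it into at most $|D||E|$ weighted paths. Route the integer parts of the weights. The remaining instance is solvable, is again Eulerian or noncrossing, and has total demand $q\le|D||E|$. Lower each capacity exceeding $q+1$ to $q$ or $q+1$, keeping its parity, and apply the unary algorithm.
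\end{proof}

The criterion has integer unknowns of two sorts:
\begin{itemize}
\item $p_{ij}(a)$, for $i\ne j$ and $a\in T_i$;
\item $z^i_{jl}=z^i_{lj}$, for distinct $i,j,l$.
\end{itemize}
Informally, $p_{ij}(a)$ counts the paths serving $D_i$ that separate the edge $a$ from the hole $H_j$, and $z^i_{jl}$ counts those that separate $H_j$ from $H_l$. Consider the following conditions, in which a relation involving an infinite distance $d(a,b)$ is omitted.

\begin{description}
\item[\rm(C1)] $d(a,b)\succeq\mu_i(a,b)$ for $a,b\in T_i$.
\item[\rm(C2)] $p_{ij}(a)+p_{ij}(b)\succeq\mu_i(a,b)\succeq p_{ij}(a)-p_{ij}(b)$ for $a,b\in T_i$, $j\neq i$.
\item[\rm(C3)] $z^i_{jl}\succeq p_{ij}(a)-p_{il}(a)$ for $a\in T_i$ and distinct $i,j,l$.
\item[\rm(C4)] $d(a,b)\succeq p_{ij}(a)+p_{ji}(b)+\sum_{l\ne i,j}z^l_{ij}$ for $a\in T_i$, $b\in T_j$, $i\ne j$.
\item[\rm(C5)] For distinct $i,j,l$, at most one of $z^i_{jl},\,z^j_{il},\,z^l_{ij}$ is nonzero.
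\end{description}

\begin{theorem}\label{tm:crit}
An Eulerian or noncrossing instance has an integer solution if and only if some integers $p,z$ satisfy {\rm(C1)--(C5)}. Given such $p,z$, an integer solution can be found in strongly polynomial time.
\end{theorem}

\begin{proof}
\emph{Necessity.} Regard an integer solution as a list of joins, with $g(st)$ joins for each $st\in D$. If $\theta=2$, the edges whose unused capacity is odd form a subgraph $Z$ with even degrees. In this case replace one join of the list by its symmetric difference with $Z$; then all unused capacities are nonnegative and even.

By Lemma~\ref{lm:dual}(i), we obtain families $\mathcal X_1,\dots,\mathcal X_k$, where $\mathcal X_i$ consists of $g(st)$ $st$-sets for each $st\in D_i$ (repetitions are allowed), and
\begin{equation}\label{eq:pack}
c(e)\succeq\sum_i\sum_{X\in\mathcal X_i}\chi^{\delta X}(e)\quad\mbox{for all $e\in E$}.
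\end{equation}
Among all such families choose ones that minimize $\sum_i\sum_{X\in\mathcal X_i}|X|\,|U-X|$. Sets may be freely replaced by their complements. We assert that
\begin{numitem}\label{eq:uncross}
if $X\in\mathcal X_i$, $Y\in\mathcal X_j$, $i\ne j$, and $X\cap T_j=Y\cap T_i=\emptyset$, then $X\cap Y=\emptyset$.
\end{numitem}
Indeed, $X-Y$ and $Y-X$ have the same traces on $T_i$ and $T_j$ as $X$ and $Y$, respectively, and they split no other $T_l$. So they can serve in place of $X$ and $Y$. In any graph on $U$,
$$\chi^{\delta X}+\chi^{\delta Y}=\chi^{\delta(X-Y)}+\chi^{\delta(Y-X)}+2\chi^F,$$
where $F$ is the set of edges between $X\cap Y$ and $U-(X\cup Y)$. Applied to $N$, this shows that the replacement preserves \eqref{eq:pack}. Applied to the complete graph, it shows that the minimized sum drops by $2|X\cap Y|\,|U-(X\cup Y)|$. The last set contains $T_i-X\ne\emptyset$, and \eqref{eq:uncross} follows.

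Let $m_i(u,v)$ be the number of sets in $\mathcal X_i$ that separate $u$ from $v$. Then $m_i(u,v)+m_i(v,w)\succeq m_i(u,w)$. Also $m_i=\mu_i$ on $T_i$, and $m_i=0$ on $T_j$ for $j\ne i$. Fix a terminal $a_j$ in each $T_j$, and put
$$
p_{ij}(a):=m_i(a,a_j),\qquad z^i_{jl}:=m_i(a_j,a_l).
$$
The triangle relations for $m_i$ give (C2) and (C3). Summing \eqref{eq:pack} along a shortest $a$--$b$ path in $N$ gives $d(a,b)\succeq\sum_im_i(a,b)$, which is (C1) or (C4).

Finally, suppose that $z^i_{jl}$ and $z^j_{il}$ are both nonzero. After complementing, some $X\in\mathcal X_i$ contains $T_l$ and avoids $T_j$, and some $Y\in\mathcal X_j$ contains $T_l$ and avoids $T_i$. This contradicts \eqref{eq:uncross}, and (C5) follows.
\medskip

\emph{Sufficiency.} By (C2), the vector $p_{ij}$ belongs to $M_i$, and
$$\|p_{ij}-\mu_i(a,\cdot)\|=p_{ij}(a)\quad\mbox{for $a\in T_i$}.$$
By (C3), $z^i_{jl}\succeq\|p_{ij}-p_{il}\|$. So (C5) implies \eqref{eq:between}, and we can form the Helly space $M$.

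For $a\in T_i$ put $\phi(a):=\hat q$, where $q=\mu_i(a,\cdot)\in M_i$. If $a,b\in T_i$, then $\rho(\phi(a),\phi(b))=\mu_i(a,b)$. If $a\in T_i$ and $b\in T_j$ with $i\ne j$, then
$$
\rho(\phi(a),\phi(b))=p_{ij}(a)+p_{ji}(b)+\sum_{l\ne i,j}\|p_{li}-p_{lj}\|.
$$
Hence (C1) and (C4) allow us to apply Lemma~\ref{lm:ext}. Let $\phi_i:U\to M_i$ be the $i$-th component of the extended map. It is constant on each $T_j$ with $j\neq i$. For an edge $e=uv$ of $N$, define
$$
c_i(e):=\|\phi_i(u)-\phi_i(v)\|.
$$
Then $c_1+\dots+c_k\le c$. By Lemma~\ref{lm:one}, it remains to show that the one-hole instance $(G,c_i,D_i)$ satisfies the cut condition, and that it is Eulerian when $\theta=2$.

It suffices to check the cut condition for inclusion-wise minimal cuts $B$ of $G$. Such a cut is a simple cycle of the dual graph. If it separates a pair of $D_i$, it passes through $H_i$ once, say via the terminals $a$ and $b$. Then the demand from $D_i$ across $B$ is $\mu_i(a,b)$. In $N$, the edges of $B$ form a sequence of paths that starts at $a$ and finishes at $b$. Each path of the sequence except the last ends in some $T_j$ with $j\ne i$, and the next one starts in the same $T_j$. Since $\phi_i$ is constant on these sets,
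$$c_i(B)\ge\|\phi_i(a)-\phi_i(b)\|=\mu_i(a,b).$$

Let $\theta=2$, and let $\kappa(u)$ be one fixed coordinate of $\phi_i(u)$. By \eqref{eq:par}, $c_i(e)\equiv\kappa(u)+\kappa(v)\pmod2$ for $e=uv$. Sum this over the edges incident to a vertex $w$ of $G$. Each face at $w$ contributes $\kappa(u)+\kappa(u')$, where $u,u'$ are the nodes that represent this face at its two boundary edges incident to $w$. The contribution is even unless the face is $H_i$. For $H_i$ it is congruent to $\mu_i(u,u')$, which is the total demand from $D_i$ at $w$. So the instance is Eulerian.
\end{proof}

\section{The algorithm and the proof of Theorem~\ref{tm:alg}}\label{sec:alg}

We use the following three results.

\begin{numitem}\label{eq:Tar}
A rational system $Au\le b$ can be solved in a number of arithmetic operations polynomial in the size of $A$ alone \cite{Tar}.
\end{numitem}
\begin{numitem}\label{eq:prox}
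Let $A$ be an integer matrix with $\nu$ columns and with subdeterminants at most $\Delta$ in absolute value. If $Au\le b$ has an integer solution, then it has one within $\ell_\infty$-distance $\nu\Delta$ of any given real solution \cite{CGST}.
\end{numitem}
\begin{numitem}\label{eq:Len}
A rational system in which $r$ unknowns are integer and the others are real can be solved in time polynomial in its size, multiplied by a computable function of $r$ \cite{Len}; see also \cite{Kan}.
\end{numitem}

For fixed $y$, the condition in the first step of the next proof is known \cite{Sch91}. The device of fixing the parities of a few unknowns is used for matching-type programs in \cite{LL}.

\begin{lemma}\label{lm:IP}
Consider a system of $m$ inequalities in $x\in\Z^n$, $y\in\Z^r$, each of the form
\begin{equation}\label{eq:form}
\lambda+\lambda'+2\langle w,y\rangle\le\beta,
\end{equation}
where $\lambda,\lambda'$ are among the \emph{literals} $\pm x_1,\dots,\pm x_n$, $w\in\{0,\pm1\}^r$, and $\beta\in\Z$. It can be solved in $f_0(r)(m+n)^{O(1)}$ arithmetic operations, for a computable function $f_0$.
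\end{lemma}

\begin{proof}
\emph{Step 1.} Fix $y\in\Z^r$. Let $\Gamma$ be the digraph on the literals that has, for each inequality \eqref{eq:form}, arcs $(-\lambda',\lambda)$ and $(-\lambda,\lambda')$ of length $\beta-2\langle w,y\rangle$. We assert that an integer $x$ exists if and only if:

(a) $\Gamma$ has no closed walk of negative length; and

(b) for each literal $\lambda$, if a walk from $-\lambda$ to $\lambda$ and a walk from $\lambda$ to $-\lambda$ have odd lengths $\alpha$ and $\alpha'$, then $\alpha+\alpha'\ge2$.

Necessity of (a) is clear. In (b), an integer solution satisfies $2\lambda\le\alpha-1$ and $-2\lambda\le\alpha'-1$.

Conversely, by (a) there is an integer \emph{potential} $\pi$, that is, a function such that $\pi({\rm head})-\pi({\rm tail})$ is at most the length for each arc. The values $\lambda^*:=(\pi(\lambda)-\pi(-\lambda))/2$ form a half-integer solution. Round each noninteger variable up or down. An inequality becomes violated only if it was tight and both of its literals increase. Avoiding this is a 2-SAT problem, whose implications are reversed tight arcs of $\Gamma$. If it is unsatisfiable, then for some $\lambda$ with $\lambda^*\notin\Z$ there are walks of tight arcs from $-\lambda$ to $\lambda$ and back. Their lengths $2\lambda^*$ and $-2\lambda^*$ violate (b). This proves the assertion, and finds $x$ from $y$ in strongly polynomial time.
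\smallskip

\emph{Step 2.} The parity of the length of an arc does not depend on $y$. For each literal $\lambda$, form a digraph $\Gamma_\lambda$ on the triples $(\omega,\eps,j)$, where $\omega$ is a literal, $\eps\in\Z/2$ and $j\in\{1,2\}$. An arc $(\omega,\omega')$ of $\Gamma$ with constant term $\beta$ yields the four arcs $(\omega,\eps,j)\to(\omega',\eps+\beta,j)$, of the same length. Add two special arcs of length $-1$:
$$
(\lambda,1,1)\to(\lambda,0,2)\quad\mbox{and}\quad(-\lambda,1,2)\to(-\lambda,0,1).
$$
A simple cycle of $\Gamma_\lambda$ uses either none or both of the special arcs. In the first case it projects to a closed walk of $\Gamma$. In the second case it projects to two walks as in (b), and its length is $\alpha+\alpha'-2$. Conversely, any two walks as in (b) lift to such a closed walk, and any closed walk of $\Gamma$ lifts when traversed twice.

So (a) and (b) hold if and only if the disjoint union of the digraphs $\Gamma_\lambda$ has a potential. Regarding $y$ as unknown again, we obtain a system
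\begin{equation}\label{eq:pot}
\pi({\rm head})-\pi({\rm tail})+2\langle w,y\rangle\le\beta,
\end{equation}
with one inequality for each arc of this union. For integer $y$, it has a real solution $\pi$ if and only if it has an integer one.
\smallskip

\emph{Step 3.} Let $\nu$ be the number of unknowns in \eqref{eq:pot}. The columns of $\pi$ form a totally unimodular matrix. Expansion along the other $r$ columns bounds all subdeterminants by $\Delta:=(2\nu)^r$.

Find a real solution by \eqref{eq:Tar}; if there is none, stop. Move the origin to the integer part of this solution. All right-hand sides are now at least $-(2r+2)$. By \eqref{eq:prox}, we may bound the absolute values of all unknowns by $R:=\nu\Delta+1$. The inequalities whose right-hand sides exceed $(2r+2)R$ become redundant, and we delete them. The remaining system has size polynomial in $m,n,r$. Solve it by \eqref{eq:Len}, with $y$ integer and $\pi$ real, and recover $x$ by Step~1.
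\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:alg}]
Compute $d$ and the $\mu_i$, and check (C1). Put $r:=\binom k3$. For each triple of holes, choose which of its three unknowns $z$ is allowed to be nonzero, and set the other two to zero. This ensures (C5).

Write each remaining unknown $z$ as $2\theta y+\zeta$ with $0\le\zeta<2\theta$, and choose the residues $\zeta$. Fix a terminal $a_i$ in each $T_i$. By (C2), we can write
$$
p_{ij}(a)=\theta x_{ij}(a)+\mu_i(a_i,a)+\eps_{ij},\qquad 0\le\eps_{ij}<\theta,
$$
with integers $x_{ij}(a)$; choose the residues $\eps_{ij}$ as well. Altogether there are at most $12^r2^{k^2}$ choices, and we try them all.

For a fixed choice, each relation in (C2)--(C4) splits into a congruence modulo $\theta$ and an inequality. The congruence contains no unknowns and is checked directly. If it holds, division by $\theta$ brings the inequality to the form \eqref{eq:form}. Apply Lemma~\ref{lm:IP}. By Theorem~\ref{tm:crit}, an integer solution of MDP exists if and only if some choice succeeds, and it is then constructed in strongly polynomial time.
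\end{proof}

\section{Five holes}\label{sec:five}

The constructions in this section and the next use holes whose demands join antipodal vertices. The loads of such a hole can be adjusted as follows.

\begin{lemma}\label{lm:anti}
Let a cycle have edges $b_1,\dots,b_{2n}$ in this order, and let each of its $n$ antipodal pairs of vertices have demand at least $g_0$. Let $\xi(b_{j+n})=-\xi(b_j)$ and $|\xi(b_j)|\le g_0/2$ for all $j$, with indices modulo $2n$. Then the demands can be routed along the cycle so that each edge $b$ carries half of the total demand plus $\xi(b)$. If the demands are even integers and the values of $\xi$ are integers of the same parity, the routing can be chosen integer.
\end{lemma}
\begin{proof}
Put $\eta_j:=(\xi(b_j)-\xi(b_{j-1}))/2$; then $\eta_{j+n}=-\eta_j$ and $|\eta_j|\le g_0/2$. Along the path $b_j\cdots b_{j+n-1}$ send half of the demand of its ends plus $\eta_j$. The extra load of $b_l$ is $\eta_{l-n+1}+\dots+\eta_l=\xi(b_l)$.
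\end{proof}

Now we prove Theorem~\ref{tm:five}. Put $n:=4m+3$. In this section the length of a path is its number of edges.
\medskip

\noindent\textbf{The graph.} Take three internally disjoint paths of length $n$ between vertices $s$ and $t$, written via edges:
$$
P=e_0\cdots e_{n-1}\ \mbox{ and }\ L=l_0\cdots l_{n-1}\ \mbox{ from $s$ to $t$},\qquad L'=l'_0\cdots l'_{n-1}\ \mbox{ from $t$ to $s$}.
$$
Draw $P$ between $L$ and $L'$. Choose vertices $u,u'$ on $P$, $v$ on $L$, and $v'$ on $L'$, whose distances from $s$ along these paths are
$$
u:\ \frac{n+1}2,\qquad v:\ \frac{n-1}2,\qquad u':\ \frac{n+3}2,\qquad v':\ \frac{n-3}2.
$$
Join $u$ to $v$ by a new path $R$ of length $n$, drawn between $P$ and $L$. Join $u'$ to $v'$ by a new path $R'$ of length $n$, drawn between $P$ and $L'$.

The resulting graph $G$ has $5n$ edges and five faces, and we make all faces holes. The outer face $H_0$ is bounded by $L\cup L'$. The vertices $u,v$ are antipodal on the cycle $P\cup L$, and $u',v'$ are antipodal on $P\cup L'$. So each face is bounded by a cycle of length $2n$.

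In each hole, give each of the $n$ antipodal pairs of vertices demand $20$. (The pairs $uv$ and $u'v'$ thus occur in two holes each.) Put
$$
c(e_0):=20n-2,\qquad c(e_1):=20n+2,\qquad c(e):=20n\ \mbox{ for all other $e$}.
$$
All data are even, so the instance is Eulerian.

\begin{lemma}\label{lm:geo}
Each demand pair is at distance $n$. Its shortest paths are the two halves of the boundary of its hole, with the following additions only: $P$ for the pair $st$; for $uv$, the path in $P\cup L$ that is not on the hole; for $u'v'$, the path in $P\cup L'$ that is not on the hole.
\end{lemma}
\begin{proof}
In $P\cup L\cup L'$ each cycle has length $2n$, and both pairs $uv$ and $u'v'$ are at distance $n$. So $G$ has no cycle shorter than $2n$. It follows that each demand pair is at distance $n$, and that distinct shortest paths for it are internally disjoint. A third shortest path therefore requires both ends to have degree $3$. The only such demand pairs are $st$, $uv$ and $u'v'$.
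\end{proof}

\noindent\textbf{Two classes of edges.} Let $\sim$ be the equivalence relation on $E$ generated by being antipodal on a hole. The outer face gives $l_i\sim l'_i$. The $j$-th edges from $u$ on the two $u$--$v$ paths of $P\cup L$ are antipodal to the same edge of $R$. This gives
$$
e_i\sim e_{n-i}\ \ (1\le i\le n-1),\qquad e_0\sim l_{n-1},\qquad l_i\sim l_{n-2-i}\ \ (0\le i\le n-2).
$$
In the same way, $R'$ gives
$$
e_i\sim e_{n+2-i}\ \mbox{ and }\ l'_i\sim l'_{n+2-i}\ \ (3\le i\le n-1),\qquad e_i\sim l'_{2-i}\ \ (i=0,1,2).
$$
These relations generate $\sim$ on $P\cup L\cup L'$.

Composing them, we get $e_i\sim e_{i+2}$ for $1\le i\le n-3$, and $l_i\sim l_{i+4}$ for $0\le i\le n-5$. Moreover, $e_1\sim e_{n-1}$, $e_1\sim l_1$, $e_2\sim l_0$, $e_0\sim l_2$ and $l_2\sim l_{n-4}$. Since $n\equiv3\pmod4$, the edges within each of the following two groups are equivalent:
\begin{itemize}
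\item \emph{red}: $e_1,\dots,e_{n-1}$, and $l_i,l'_i$ with $i\equiv0,1\pmod4$;
\item \emph{blue}: $e_0$, and $l_i,l'_i$ with $i\equiv2,3\pmod4$.
\end{itemize}
Each generating relation preserves the color, because $n-2\equiv n+2\equiv1\pmod 4$. Give each edge of $R\cup R'$ the color of its antipodes. Then the two colors are exactly the classes of $\sim$. Note that
\begin{numitem}\label{eq:count}
$P$ has $4m+2$ red edges and one blue edge, whereas each of $L,L'$ has $2m+2$ red and $2m+1$ blue edges.
\end{numitem}

\begin{lemma}\label{lm:forced}
In every solution the path $P$ has weight $1/m$.
\end{lemma}
\begin{proof}
The total demand is $100n$ and the total capacity is $100n^2$. By Lemma~\ref{lm:geo}, a solution saturates all edges and uses only shortest paths.

Antipodal edges have the same color. So all halves of the boundary of a hole $H$ contain the same number $r_H$ of red edges. Each edge lies on two holes, and hence $G$ has $\sum_Hr_H$ red edges. The three shortest $u$--$v$ paths have equally many red edges, since each of the two in $P\cup L$ bounds a hole together with $R$. The same is true for $u'v'$. Thus each shortest path for a pair of $H$ has $r_H$ red edges, with the sole exception of $P$. By \eqref{eq:count}, $P$ has $r_{H_0}+2m$ red edges.

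If $P$ has weight $\tau$, the total load of the red edges is therefore $20n\sum_Hr_H+2m\tau$. Their total capacity is $20n\sum_Hr_H+2$. So $\tau=1/m$.
\end{proof}

\begin{lemma}\label{lm:feas}
The instance has a solution.
\end{lemma}
\begin{proof}
Send $\tau:=1/m$ along $P$. The remaining demands are at least $19$. Suppose that each of them is split equally between the two halves of its hole. The load of an edge $e$ is then $20n+\tau\omega(e)$, where $\omega$ equals $1$ on $P$, $-1/2$ on $L\cup L'$, and $0$ elsewhere.

Put $h(e):=c(e)-20n-\tau\omega(e)$. By \eqref{eq:count}, $h$ sums to $2-2m\tau=0$ over the red edges, and to $-2+2m\tau=0$ over the blue edges. Also $\sum_e|h(e)|\le4+2n/m\le18$.

Consider the auxiliary graph with vertex set $E$ in which two edges of $G$ are joined for each hole on which they are antipodal. Its components are the two color classes. So it admits a flow whose net outflow at each $e$ is $h(e)$, and whose absolute values are at most $9$. In other words, there are numbers $\xi_H(e)$, for edges $e$ of holes $H$, such that:
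\begin{itemize}
\item $|\xi_H(e)|\le9$, and $\xi_H$ takes opposite values on antipodal edges of $H$;
\item $\xi_H(e)+\xi_{H'}(e)=h(e)$ for the two holes $H,H'$ containing $e$.
\end{itemize}
Applying Lemma~\ref{lm:anti} to each hole with $\xi=\xi_H$ makes the load equal to $c$.
\end{proof}

Lemmas~\ref{lm:forced} and~\ref{lm:feas} prove Theorem~\ref{tm:five}.

\section{Arbitrarily many holes}\label{sec:NP}

It remains to prove Theorem~\ref{tm:NP}. Membership in NP is clear. We reduce from the following problem.

\begin{numitem}\label{eq:Ax}
Given a matrix $A$ with $r$ columns, with entries in $\{0,\dots,K\}$ and no zero row or column, decide whether $Ax=\mathbf 1$ has a $1/K$-integer solution $x\in[0,1]^r$.
\end{numitem}

This problem is NP-hard. Indeed, take the equations of an instance of exact cover \cite{Karp}. For each unknown $x_i$, add a new unknown $x'_i$ and the equation $x_i+Kx'_i=1$. This forces $x_i\in\{0,1\}$ and allows both values.
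\medskip

\noindent\textbf{The graph.} Draw the following curves in a rectangle $\Omega$.

1) Draw two horizontal segments from the left side of $\Omega$ to the right side. Between them place disjoint circles $O_1,\dots,O_r$, from left to right. These $r+2$ curves are the \emph{walls}.

2) For each row $j$ of $A$, take a horizontal spine above the upper segment. For each $i$, attach to it $A_{ji}$ vertical teeth that end inside the upper half of $O_i$. The boundary of a thin neighborhood of this tree is the $j$-th \emph{upper comb}. It is a simple closed curve.

3) Define the $j$-th \emph{lower comb} symmetrically, with its spine below the lower segment.

Place the spines at different heights and the teeth at different abscissae, so that the curves meet only in transversal double crossings. Together with the boundary of $\Omega$, the curves form a connected set.

Let $G$ be dual to this drawing. It has a vertex in each region of $\Omega$, and an edge across each piece into which the crossings divide the curves. The bounded faces of $G$ are quadrangles, one for each crossing. For a curve $C$, the edges across $C$ form a cut $E_C$. This cut contains two opposite edges of each quadrangle whose crossing lies on $C$.

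Let $s$ and $t$ be the regions between the two segments that adjoin the left and right sides of $\Omega$, respectively. Both lie on the outer face of $G$. Each circle is joined by teeth to both segments. So, after the edges across the walls are deleted, the component containing $s$ and $t$ is a chain of $r$ cycles. Its $i$-th cycle consists of a path $P_i^+$ passing above $O_i$ and a path $P_i^-$ passing below it. The path $P_i^+$ crosses the $j$-th upper comb $2A_{ji}$ times and crosses no lower comb; symmetrically for $P_i^-$.
\medskip

\noindent\textbf{Capacities and demands.} Put $b(C):=0$ for a wall, $b(C):=2$ for an upper comb, and $b(C):=2(\sum_iA_{ji}-1)$ for the $j$-th lower comb. Let $Q_0:=P_1^+\cdots P_r^+$. Changing $\chi^{Q_0}$ by an even number on one edge of each $E_C$, we obtain an integer function $\gamma$ on $E$ with
$$
\gamma\equiv\chi^{Q_0}\pmod2\quad\mbox{and}\quad\gamma(E_C)=b(C)\ \mbox{ for all curves $C$}.
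$$
Let $W:=2(1+|E|+\sum_e|\gamma(e)|)$, and make all faces holes. Both diagonals of each bounded face get demand $W$. In the outer face, the pair $st$ gets demand $1$. The capacity of an edge $e$ is $\gamma(e)$ plus $W$ for each bounded face containing $e$. The instance is Eulerian, and its data are polynomially bounded.

\begin{lemma}
This instance has a $1/K$-integer solution if and only if problem \eqref{eq:Ax} has one.
\end{lemma}
\begin{proof}
Take a $1/K$-integer solution of MDP. If a curve $C$ contains $n_C$ crossings, then $c(E_C)=b(C)+2Wn_C$. The cut $E_C$ separates both diagonals of the corresponding $n_C$ quadrangles. Therefore the $s$--$t$ flow puts total load at most $b(C)$ on $E_C$. In particular, it crosses no wall, and so it stays in the chain of cycles. Let $x_i$ be its amount on $P_i^+$. The upper combs give $Ax\le\mathbf1$. The lower combs give $A(\mathbf1-x)\le A\mathbf1-\mathbf1$. So $Ax=\mathbf1$.

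Conversely, let $x$ solve \eqref{eq:Ax}. Multiply the capacities and demands by $K$; we construct an integer solution. Choose $s$--$t$ paths $Q_1,\dots,Q_K$ in the chain so that exactly $Kx_i$ of them use $P_i^+$, for each $i$. Put
$$h:=K\gamma-\chi^{Q_1}-\dots-\chi^{Q_K}.$$
Then $h(E_C)=0$ for each curve $C$. Also the edges on which $h$ is odd form a subgraph with even degrees. So there are numbers $\eps(F)\in\{0,1\}$ for the faces $F$, with $\eps=0$ on the outer face, such that $h(e)\equiv\eps(F)+\eps(F')\pmod2$ whenever $e$ lies between $F$ and $F'$.

Follow a curve $C$, and let $F_0,e_1,F_1,\dots,e_q,F_q=F_0$ be the faces and edges of $G$ that it meets. If $C$ is a segment, take the outer face as $F_0$. Put
$$\xi_0:=\eps(F_0),\qquad \xi_l:=\xi_{l-1}-h(e_l)\quad(l=1,\dots,q).$$
Then $\xi_q=\xi_0$, $\ \xi_l\equiv\eps(F_l)\pmod2$, and $|\xi_l|\le1+\sum_e|h(e)|\le KW/2$. Require each bounded face $F_l$ to put load $KW-\xi_l$ on $e_l$ and load $KW+\xi_l$ on $e_{l+1}$, with indices modulo $q$. Do this for all curves.

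The two numbers $\xi$ obtained at a quadrangle have the same parity. So Lemma~\ref{lm:anti} provides an integer routing of its diagonals with the required loads. In total, the diagonals put on $e_l$ the load $KW$ for each bounded face containing it, plus $\xi_{l-1}-\xi_l=h(e_l)$. (For a segment, $\xi_0=0$.) Together with $Q_1,\dots,Q_K$, this is exactly $Kc(e_l)$.
\end{proof}

This proves Theorem~\ref{tm:NP}.

\end{document}
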